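# Profinite invariance of rational rank and the congruence subgroup problem in type D₄

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which pairs of distinct ℚ-ranks occur for profinitely isomorphic irreducible arithmetic lattices in any given semisimple Lie group other than SU(n,1). In particular, we show unconditionally that uniformity is not a profinite property of irreducible lattices in a fixed Lie group. There are two new ingredients. We prove the higher rank case of Serre's congruence subgroup conjecture for all non-trialitarian groups of type D₄ over number fields. We also prove that, for odd n, the profinite completion of a closed hyperbolic n-manifold group has virtual cohomological dimension at least n.

## 1. Introduction

Throughout, $G$ is a connected semisimple Lie group with finite center and no compact factors. It has *type* $X$ if all simple factors of its complexified Lie algebra have type $X$. Two groups are *profinitely commensurable* if they have finite index subgroups with isomorphic profinite completions.

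An irreducible arithmetic lattice in $G$ comes from a simply connected, absolutely almost simple group $\mathbf G$ over a number field $k$. Its ℚ-rank is $\operatorname{rank}_k\mathbf G$, which vanishes exactly when the lattice is uniform.

### Previous results

The best previous results are due to Kammeyer [Ka]. Suppose first that $G$ is not locally isomorphic to $\mathrm{SO}(n,1)$ or $\mathrm{SU}(n,1)$.

* If $G$ does not have type $D_{2m}$, profinitely commensurable irreducible lattices in $G$ have the same ℚ-rank [Ka, Theorem 1].
* For certain $G$ of type $D_{2m}$, the pair of ranks $(m,m-1)$ occurs. For $m\ge3$ it is the only such pair, and he determines the groups $G$ [Ka, Theorem 2 and the remark after it].
* In type $D_4$ he obtains the pair $(1,0)$ *assuming* Serre's conjecture for anisotropic groups of type ${}^2D_4$ [Ka, Theorem 3]. He reports, citing Rapinchuk, that the required case is open.

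In type $D$, Serre's conjecture was known for isotropic groups (Raghunathan [Rag2]), for spin groups of quadratic forms (Kneser [Kn]), and for $D_n$ with $n\ge5$ (Rapinchuk and Tomanov; see [PlR, Ch. 9]). The recent general result [Rap] concerns infinite sets of places and does not apply to lattices.

For $\mathrm{SO}(n,1)$, Kammeyer observes that the ℚ-rank is a profinite invariant among lattices that are good in Serre's sense. This covers arithmetic lattices of simplest type. It does not cover the other arithmetic lattices in odd dimensions $n\ge5$.

### New results

Let $E(G)$ be the set of pairs $(r,s)$ with $r>s$ that are the ℚ-ranks of two profinitely commensurable irreducible arithmetic lattices in $G$.

**Theorem A.** *Suppose $G$ is not locally isomorphic to $\mathrm{SU}(n,1)$ with $n\ge2$.*

* *(a) If $G$ has type $D_4$, is not simple, and has a factor $\mathfrak{so}(7,1)$, then $E(G)=\{(1,0)\}$.*
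* *(b) If $G$ has type $D_4$ and no factor $\mathfrak{so}(7,1)$, then $E(G)=\{(2,1)\}$.*
* *(c) If $m\ge3$ and every factor of $G$ is $\mathfrak{so}(2m,2m)$, $\mathfrak{so}^*(4m)$ or $\mathfrak{so}(4m,\mathbb C)$, then $E(G)=\{(m,m-1)\}$.*
* *(d) In all other cases, including $\mathrm{SO}^0(n,1)$ for every $n\ge 2$, the set $E(G)$ is empty.*

Arithmeticity is automatic here unless $G$ is locally $\mathrm{SO}(n,1)$. The new parts are the unconditional classification for every $G$ of type $D_4$, and the case of $\mathrm{SO}(n,1)$ for odd $n\ge5$. The rest is due to Kammeyer.

**Corollary.** *For $G$ as in Theorem A, uniformity fails to be a profinite property of irreducible arithmetic lattices exactly in case (a). In particular, there are two irreducible finite volume manifolds covered by $\mathbb H^7\times\mathbb H^7$, one compact and one not, whose fundamental groups have isomorphic profinite completions.*

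Theorem A rests on the next two theorems.

**Theorem B.** *Let $\mathbf G$ be a simply connected group of type ${}^1D_4$ or ${}^2D_4$ over a number field $k$. Let $S$ be a finite set of places containing the archimedean ones, with $\sum_{v\in S}\operatorname{rank}_{k_v}\mathbf G\ge2$. Then the $S$-congruence kernel of $\mathbf G$ is central and finite.*

**Theorem C.** *Let $n\ge3$ be odd and let $\Lambda\le \mathrm{SO}^0(n,1)$ be any uniform lattice, arithmetic or not. For every prime $p>n$, every open subgroup of $\widehat\Lambda$ has cohomological $p$-dimension at least $n$. Consequently, $\Lambda$ is not profinitely commensurable with any non-uniform arithmetic lattice in $\mathrm{SO}^0(n,1)$.*

We do not settle the case of $\mathrm{SU}(n,1)$, nor that of general non-arithmetic lattices in $\mathrm{SO}(n,1)$.

## 2. A criterion for centrality

Let $\mathbf G$ be simply connected and absolutely almost simple over $k$, and isotropic at some place of $S$. Let $\Gamma=\mathbf G(\mathcal O_S)$. Let $\widehat G$ be the completion of $\mathbf G(k)$ with respect to the finite index subgroups of $\Gamma$. There is an exact sequence
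$$1\to C\to\widehat G\xrightarrow{\ \pi\ }\mathbf G(\mathbb A_S)\to1,$$
where $\mathbb A_S$ denotes the adeles away from $S$. The *congruence kernel* $C$ is a closed subgroup of the open profinite subgroup $\widehat\Gamma$. The group $\widehat G$ is locally compact and metrizable, and $\pi$ is open and proper. If $C$ is central, then it is finite [PR1, Theorem 2]. For $p\notin S$ we regard $\mathbf G(k_p)$ as a subgroup of $\mathbf G(\mathbb A_S)$.

We use the following standard facts.

**(F1)** *Strong approximation* [PlR, Theorem 7.12]. If $\mathbf M$ is simply connected, almost simple over $k$, and isotropic at some place of a finite set $T$, then $\mathbf M(k)$ is dense in $\mathbf M(\mathbb A_T)$. For $\mathbf M\le\mathbf G$ and $T=S$, properness of $\pi$ then shows that the closure of $\mathbf M(k)$ in $\widehat G$ maps onto $\mathbf M(\mathbb A_S)$.

**(F2)** Let $\mathbf M$ be simply connected, absolutely almost simple and isotropic over a local field $F$ of characteristic zero. Then proper normal subgroups of $\mathbf M(F)$ are central [PlR, §7.2], and proper open subgroups are compact [Pr]. The action of $\mathbf M(F)$ on its quotient by any lattice is mixing [HM].

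The next criterion is modelled on one of Prasad and Rapinchuk [PR2, §2]. They use centralizers of elements of $C$. We use intersections of conjugate subgroups.

Let $\mathbf H\le\mathbf G$ be a $k$-subgroup, and let $\widehat H$ be the closure of $\mathbf H(k)$ in $\widehat G$. For $p\notin S$ define the closed subgroup
$$B_p=\mathbf G(k_p)\cap\bigcap_{c\in C}\pi\big(\widehat H\cap c\widehat Hc^{-1}\big).$$

**Proposition 1.** *Suppose that*

1. *every proper normal subgroup of $\mathbf G(k)$ is central;*
2. *some noncentral element of $\mathbf G(k)$ centralizes $\mathbf H(k)$;*
3. *$B_p$ is noncompact for every $p\notin S$.*

*Then $C$ is central in $\widehat G$.*

*Proof.* By (1), $\mathbf G(k)$ is perfect and has no proper subgroup of finite index.

Put $C_H=C\cap\widehat H$. Let $C'$ be an open subgroup of $C$ containing $C_H$, and let $\mathcal N$ be its normalizer in $\widehat G$. Choose an open normal subgroup $U$ of $\widehat\Gamma$ with $U\cap C\subset C'$. Then $[U,C]\subset C'$, so $U\subset\mathcal N$ and $\mathcal N$ is open.

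We claim that $B_p\subset\pi(\mathcal N)$. Let $b\in B_p$ and fix a lift $y\in\widehat H$. Given $c\in C'$, choose a lift $y_c\in\widehat H\cap c\widehat Hc^{-1}$ of $b$. Then
$$(c^{-1}y_c\,c)\,y_c^{-1}\in\widehat H\cap C=C_H,$$
so $y_c\,c\,y_c^{-1}\in C'$. Since $y\in C_H\,y_c$, also $ycy^{-1}\in C'$. Thus $yC'y^{-1}\subset C'$. Both groups have the same finite index in $C$, so $y\in\mathcal N$, as claimed.

By (3), the open subgroup $\pi(\mathcal N)\cap\mathbf G(k_p)$ of $\mathbf G(k_p)$ is noncompact. By (F2) it equals $\mathbf G(k_p)$. These groups generate a dense subgroup of $\mathbf G(\mathbb A_S)$ and $\pi(\mathcal N)$ is open, so $\widehat G=\mathcal NC$. Hence $[\widehat G:\mathcal N]\le[C:C']<\infty$. It follows that $\mathcal N$ contains $\mathbf G(k)$, and so $\mathcal N=\widehat G$. Moreover, $\mathbf G(k)$ acts trivially on the finite group $C/C'$.

The intersection of all such $C'$ is $C_H$. Therefore $C_H$ is normal in $\widehat G$ and $[\mathbf G(k),C]\subset C_H$. The centralizer of $C_H$ in $\mathbf G(k)$ is then normal, and it is noncentral by (2). By (1) and density, $C_H$ is central in $\widehat G$.

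For $c\in C$, the map $g\mapsto gcg^{-1}c^{-1}$ is now a homomorphism from the perfect group $\mathbf G(k)$ to the abelian group $C_H$. It is trivial, so $c$ is central. ∎

## 3. Proof of Theorem B

We verify the hypotheses of Proposition 1. The idea of applying strong approximation to stabilizers of pairs of vectors goes back to Kneser [Kn]. Hypothesis (1) is known for non-trialitarian groups of type $D_4$; see [PlR, Ch. 9] and [PR1, §3.5].

### 3.1. Notation

Over a number field, a Brauer class of order two is represented by a quaternion algebra. So $\mathbf G=\operatorname{Spin}(V,h)$, where $V$ is free of rank four over a possibly split quaternion algebra $D$, and $h$ is a nondegenerate skew-hermitian form.

Let $w$ be a place. If $D_w$ splits, Morita equivalence identifies submodules of $V_w$ with subspaces of an 8-dimensional quadratic space over $k_w$ (the *split case*). Otherwise $V_w$ is a 4-dimensional space over $D_w$ (the *division case*). Vectors and hyperbolic planes at $w$ are taken in these spaces.

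The *degree* of a submodule is half its dimension over the base field. In the split case this is the dimension of the corresponding subspace. A nondegenerate submodule $U$ of degree $d$ determines a subgroup $\operatorname{Spin}(U)\le\mathbf G$. This is a form of $\operatorname{Spin}_d$ acting trivially on $U^\perp$, and it is isotropic if and only if $U$ is. For $d=4$ it is simply connected of type $A_1\times A_1$, and it is almost simple over the base field if the discriminant of $U$ is a nonsquare.

We need two elementary observations.

**(O1)** If $U\subset V_w$ is nondegenerate, the map $s\mapsto sU$ from $\mathbf G(k_w)$ to the Grassmannian is open. Indeed, its differential is onto $\operatorname{Hom}_{D_w}(U,U^\perp)$.

**(O2)** Let $W\subset V_w$ be nondegenerate of degree 4. Let $U,L\subset W$ have degree 2, with $U$ nondegenerate. Then there are $u\in\operatorname{Spin}(W)(k_w)$ arbitrarily close to $1$ with $U+uL=W$. Indeed, over the algebraic closure the orbit of $U$ is dense in the Grassmannian of $W$. So the condition on $u$ defines a nonempty Zariski open subset of the connected group $\operatorname{Spin}(W)$.

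### 3.2. The subgroup H

Fix $v\in S$ at which $\mathbf G$ is isotropic. There are two cases.

* *Case I:* $\mathbf G$ is isotropic at another place of $S$.
* *Case II:* it is not, so $V_v$ has Witt index at least 2.

Write $V_v=W_v\perp P_v$ with both summands of degree 4 and $P_v$ isotropic. In Case II, choose $W_v$ isotropic too.

At every finite place $p$ the space $V_p$ is isotropic, because $\mathbf G$ is not of type $A$. So $V_p$ has a nondegenerate submodule of degree 2 with isotropic complement. By weak approximation in $V$ and (O1), we can choose a nondegenerate submodule $A=aD\subset V$ of degree 2 such that

* $A_p^\perp$ is isotropic at the finitely many $p\notin S$ where $D$ ramifies;
* $A_v\subset W_v$, after moving the decomposition of $V_v$ by an element of $\mathbf G(k_v)$.

At the other places $p\notin S$, the space $A_p^\perp$ is a 6-dimensional quadratic space, so it is also isotropic.

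Put $\mathbf H=\operatorname{Spin}(A^\perp)$. It is simply connected of type $A_3$, and isotropic at $v$ and at all $p\notin S$. It commutes with the torus $\operatorname{Spin}(A)$, which has infinitely many $k$-points. This gives hypothesis (2).

By (F1), $\pi(\widehat H)=\mathbf H(\mathbb A_S)$. Conjugation by $\widehat H$ permutes the groups $\widehat H\cap c\widehat Hc^{-1}$, so $B_p$ is a normal subgroup of $\mathbf H(k_p)$. If $B_p$ is infinite, then (F2) gives $B_p=\mathbf H(k_p)$, which is noncompact. **It therefore remains to show that each $B_p$ is infinite.**

### 3.3. A density lemma

Call a point $u$ of $\mathbf G$, over $k$ or a completion, *regular* if $A+uA$ is nondegenerate of degree 4. This is a Zariski open condition. For regular $u$ put $P(u)=(A+uA)^\perp$. Over a completion, $P(u)$ depends continuously on $u$.

**Lemma 2.** *The set $\mathcal D$ of regular $g\in\mathbf G(k)$ such that $P(g)$ is isotropic at $v$ is dense in $\widehat G$.*

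*Proof.* Let $\Omega\subset\mathbf G(k_v)$ be the set of regular $u$ with $P(u)$ isotropic. It is open by (O1), and nonempty by (O2) applied to $W_v$. We must show that $\Omega$ meets $g_0N$ for each $g_0\in\mathbf G(k)$ and each finite index subgroup $N\le\Gamma$.

*Case I.* By (F1) with $T=S\setminus\{v\}$, the group $\Gamma$ is dense in $\mathbf G(k_v)$. So the closure of $N$ has finite index, and by (F2) it is all of $\mathbf G(k_v)$. Thus $g_0N$ meets $\Omega$.

*Case II.* Here $N$ is a lattice in $\mathbf G(k_v)$. Choose an isotropic vector $f\in W_v$ lying in neither $A_v$ nor $A_v^\perp$. In the division case any nonzero isotropic vector will do. In the split case one exists because the isotropic vectors of $W_v$ are Zariski dense in a 3-dimensional cone, which is not contained in two planes.

Complete $f$ to a hyperbolic pair $e,f$ in $W_v$. Choose $\lambda_j\in k_v^\times$ with $|\lambda_j|\to\infty$. Let $t_j\in\mathbf G(k_v)$ act by
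$$e\mapsto e\lambda_j^2,\qquad f\mapsto f\lambda_j^{-2},$$
and trivially on $\langle e,f\rangle^\perp$. These elements exist because the square of a cocharacter of the special orthogonal group lifts to the spin group.

A submodule $B$ near $A_v$ satisfies $f\notin B$ and $B\not\subset f^\perp$. In the division case it is spanned by a vector $e+f\beta+z$ with $z\in\langle e,f\rangle^\perp$, and so $t_jB\to\langle e\rangle$. In the split case it has a basis
$$e+f\beta+z,\qquad f\beta'+z'$$
with $z,z'\in\langle e,f\rangle^\perp$ and $z'\neq0$, and so $t_jB\to\langle e,z'\rangle$. These bases can be chosen continuously in $B$. Hence in both cases there is a submodule $L\subset W_v$ of degree 2 such that $t_jB\to L$ as $j\to\infty$ and $B\to A_v$ jointly.

By (O2), choose $u\in\operatorname{Spin}(W_v)(k_v)$ with $A_v+uL=W_v$. As $x\to u$, $y\to1$ and $j\to\infty$, we get
$$A_v+xt_jyA_v\to W_v.$$
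Since $W_v^\perp$ is isotropic, (O1) gives open neighborhoods $X$ of $u$ and $Y$ of $1$ in $\mathbf G(k_v)$ with $Xt_jY\subset\Omega$ for all large $j$. By mixing on $\mathbf G(k_v)/N$, the set $t_jYN$ meets $X^{-1}g_0N$ for large $j$. So $Xt_jY$ meets $g_0N$. ∎

### 3.4. Conclusion

Fix $p\notin S$. We first find a nondegenerate $P\subset A_p^\perp$ of degree 4 with nonsquare discriminant.

The space $A_p^\perp$ contains a hyperbolic plane. This plane represents every nonzero scalar $t$ in the split case, and every nonzero pure quaternion $t$ in the division case. Take $P=\langle t\rangle\perp P_0$. Here $P_0\subset A_p^\perp$ is a fixed nondegenerate subspace orthogonal to the plane, of dimension 3 or 1 respectively. The discriminant of $P$ is a constant times $t$ or $t^2$ respectively. In the division case, $t^2$ runs through all nontrivial square classes of $k_p$, and there are at least three. So a suitable $t$ exists.

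We claim that $\operatorname{Spin}(P)(k_p)\subset B_p$. Let $b\in\operatorname{Spin}(P)(k_p)$ and $c\in C$.

Let $\mathcal U$ be an open neighborhood of $c$ in $\widehat G$, and $\mathcal V$ an open neighborhood of $1$ in $\mathbf G(k_p)$. Consider
$$\{x\in\mathcal U:\ \pi(x)_p\text{ is regular and }P(\pi(x)_p)\in\mathcal V\cdot P\}.$$
This set is open by (O1). It is also nonempty. Indeed, $\pi(\mathcal U)$ is a neighborhood of $1$, so by (O2) it contains some $u\in\operatorname{Spin}(P^\perp)(k_p)$ with $A_p+uA_p=P^\perp$. By Lemma 2 the set meets $\mathcal D$. Shrinking $\mathcal U$ and $\mathcal V$, we obtain $g_i\in\mathcal D$ and $s_i\in\mathbf G(k_p)$ with
$$g_i\to c,\qquad s_i\to1,\qquad P(g_i)_p=s_iP.$$

The simply connected $k$-group $\mathbf M_i=\operatorname{Spin}(P(g_i))$ lies in $\mathbf H\cap g_i\mathbf Hg_i^{-1}$. It is almost simple over $k$, since the discriminant of $P(g_i)$ is a nonsquare at $p$. It is isotropic at $v$, since $g_i\in\mathcal D$. By (F1), the element $s_ibs_i^{-1}\in\mathbf M_i(k_p)$ therefore has a lift
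$$y_i\in\widehat H\cap g_i\widehat Hg_i^{-1}.$$
Since $\pi(y_i)\to b$ and $\pi$ is proper, a subsequence of $(y_i)$ converges to a lift $y$ of $b$. Both $y$ and $c^{-1}yc=\lim g_i^{-1}y_ig_i$ lie in $\widehat H$. Thus $b\in\pi(\widehat H\cap c\widehat Hc^{-1})$, which proves the claim.

So $B_p$ is infinite, and Proposition 1 proves Theorem B. ∎

## 4. Proof of Theorem C

We show that the fundamental class survives in a finite quotient. The class in K-theory that we use is Goncharov's [Go]. Detecting K-theory classes by reduction modulo primes is also a known idea; compare [AB]. Stover [St] proved an analogue of the dimension bound for ball quotients of simplest type.

Write $n=2m-1$ and fix a prime $p>n$. Every open subgroup of $\widehat\Lambda$ is again the completion of a uniform lattice, and $\operatorname{cd}_p$ does not increase on passing to closed subgroups. So it suffices to prove $\operatorname{cd}_p\widehat\Lambda\ge n$ after replacing $\Lambda$ by a finite index subgroup. By Selberg's lemma we may assume that $\Lambda$ is a torsion-free lattice in $\operatorname{Spin}(n,1)$. Let $[M]\in H_n(\Lambda,\mathbb Z)$ be the fundamental class of $M=\Lambda\backslash\mathbb H^n$.

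**Step 1: the half-spin representation.** Since $n$ is odd, there are anticommuting hermitian matrices $\gamma_1,\dots,\gamma_n$ of size $d=2^{m-1}$ over $\mathbb Z[i]$ with $\gamma_j^2=1$ and $\gamma_1\cdots\gamma_n$ scalar. The $\gamma_j$ and their commutators span a copy of $\mathfrak{so}(n,1)$. This defines a representation $\rho:\operatorname{Spin}(n,1)\to \mathrm{GL}_d(\mathbb C)$ and an equivariant map $\mathbb H^n\to \mathrm{GL}_d(\mathbb C)/\mathrm U(d)$.

By Calabi–Weil local rigidity, $\Lambda$ can be conjugated to have algebraic entries [Rag1, Chs. VI–VII]. So we may assume $\rho(\Lambda)\subset \mathrm{GL}_d(R)$, where $R=\mathcal O_F[1/a]$ for a number field $F\subset\mathbb C$ and a positive integer $a$ divisible by $p$.

The formula
$$\omega_d(X_1,\dots,X_n)=\sum_{\sigma}\operatorname{sgn}(\sigma)\operatorname{tr}(X_{\sigma(1)}\cdots X_{\sigma(n)})$$
on hermitian matrices defines an invariant, hence closed, form on $\mathrm{GL}_d(\mathbb C)/\mathrm U(d)$. Under block sum, $\omega_{d+d'}$ restricts to $\omega_d+\omega_{d'}$. These forms therefore define a linear map, the Borel class,
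$$\beta:H_n(\mathrm{GL}(R),\mathbb Q)\to\mathbb C.$$
It vanishes on *decomposable* classes, meaning sums of block sum products of classes of positive degree.

We have $\omega_d(\gamma_1,\dots,\gamma_n)=n!\operatorname{tr}(\gamma_1\cdots\gamma_n)\neq0$. So $\omega_d$ pulls back to a nonzero multiple of the volume form of $\mathbb H^n$, and $\beta(\rho_*[M])\ne0$. Thus $\rho_*[M]$ is not rationally decomposable.

**Step 2: passage to K-theory.** The stable stems $\pi_i^s$ have no $p$-torsion for $0<i<2p-3$, and $n<2p-3$. So for every connective spectrum $\mathbf E$, the Hurewicz map $\pi_n(\mathbf E)\otimes\mathbb Z_{(p)}\to H_n(\mathbf E;\mathbb Z_{(p)})$ is an isomorphism.

Apply this to the connective K-theory spectrum of a ring $R'$. Its infinite loop space has base component $B\mathrm{GL}(R')^+$. The homology suspension, followed by the inverse of the Hurewicz map, gives a homomorphism
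$$\theta_{R'}:H_n(\mathrm{GL}(R'),\mathbb Z)\to K_n(R')\otimes\mathbb Z_{(p)}$$
that is natural in $R'$. It sends the Hurewicz image of $x\in K_n(R')$ to $x\otimes1$. It kills decomposable classes, because the homology suspension does.

By the Milnor–Moore theorem, $H_n(\mathrm{GL}(R'),\mathbb Q)$ is spanned by the Hurewicz image and the decomposable classes. So the kernel of $\theta_{R'}\otimes\mathbb Q$ consists exactly of the decomposable classes. By Step 1, the element $\xi=\theta_R(\rho_*[M])$ has infinite order.

**Step 3: reduction modulo a prime.** We claim that $\xi$ has nonzero image in $K_n(R/\mathfrak q)\otimes\mathbb Z_{(p)}$ for some maximal ideal $\mathfrak q$.

Let $\Pi=\pi_1^{\text{ét}}(\operatorname{Spec}R)$. By Soulé's theorem ([So]; see also [We, §VI.8]), the étale Chern class
$$K_{2m-1}(R)\otimes\mathbb Z_p\to H^1_{\text{ét}}(R,\mathbb Z_p(m))=H^1(\Pi,\mathbb Z_p(m))$$
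has finite kernel. It is compatible with reduction to residue fields. The image of $\xi$ is thus a non-torsion class. Represent it by a continuous cocycle $\varphi:\Pi\to\mathbb Z_p$, where $\Pi$ acts through the $m$-th power $\chi$ of the cyclotomic character.

Suppose all reductions of $\xi$ vanish. Then $\varphi(g)\in(\chi(g)-1)\mathbb Z_p$ for every Frobenius element $g$. This condition on $g$ is closed, because $\mathbb Z_p$ is compact. By Chebotarev's theorem it holds for all $g\in\Pi$.

Hence $\varphi$ vanishes on $\ker\chi$ and factors through the abelian group $\chi(\Pi)$. The identity $\varphi(gh)=\varphi(hg)$ now reads
$$(\chi(h)-1)\varphi(g)=(\chi(g)-1)\varphi(h).$$
Fix $h$ with $\chi(h)\ne1$. Then $(\chi(h)-1)\varphi$ is a coboundary, so the class of $\varphi$ is torsion. This contradiction proves the claim.

**Step 4: conclusion.** By naturality of $\theta$, the image of $[M]$ in the finite group $H_n(\mathrm{GL}_d(R/\mathfrak q),\mathbb Z)$ has nonzero $p$-part. By the universal coefficient theorem, for some $r$ there is a class in $H^n(\mathrm{GL}_d(R/\mathfrak q),\mathbb Z/p^r)$ whose pullback to $\Lambda$ is nonzero. This pullback factors through $H^n(\widehat\Lambda,\mathbb Z/p^r)$. So $\operatorname{cd}_p\widehat\Lambda\ge n$.

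Finally, a non-uniform arithmetic lattice in $\mathrm{SO}^0(n,1)$ is of simplest type, and therefore good [KRS, Theorem 6.5]. This means that the group and its profinite completion have the same cohomology with finite coefficients. A torsion-free finite index subgroup has cohomological dimension $n-1$, so its completion has $\operatorname{cd}_p\le n-1$. This proves the last assertion of Theorem C. ∎

## 5. Proof of Theorem A

Dividing by a finite central subgroup changes neither the ℚ-rank nor the profinite commensurability class. So $E(G)$ depends only on the Lie algebra of $G$.

For $G=\mathrm{SO}^0(n,1)$ the only possible ranks are 0 and 1. If $n$ is odd, Theorem C gives $E(G)=\emptyset$. If $n$ is even, all arithmetic lattices are of simplest type and hence good. As noted in [Ka], the completion then detects the virtual cohomological dimension, which is $n$ for uniform lattices and $n-1$ otherwise.

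For the remaining groups not of type $D_{2m}$, we have $E(G)=\emptyset$ by [Ka, Theorem 1]. From now on $G$ has type $D_{2m}$ with $m\ge2$, and real rank at least 2. We follow Kammeyer's method of comparing local Tits indices.

### 5.1. Tits indices

Let $\mathbf G$ be a $k$-group of type $D_{2m}$ with Dynkin diagram $\Delta$, numbered as in Bourbaki. For each place $v$, fix an embedding $\bar k\to\bar k_v$, and let $I_v(\mathbf G)\subset\Delta$ be the set of vertices distinguished over $k_v$. The $k$-rank is the number of distinguished Galois orbits in $\Delta$. Harder's local-global principle gives the following [Ka, Proposition 8].

**(H)** A Galois orbit is distinguished over $k$ if and only if it lies in every $I_v(\mathbf G)$.

Call a vertex *movable* if some diagram automorphism moves it. The movable vertices are $\alpha_1,\alpha_3,\alpha_4$ for $m=2$, and $\alpha_{2m-1},\alpha_{2m}$ for $m\ge3$. Tits's tables [Ti] give the following facts.

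* **(L1)** If $I_v$ contains two movable vertices, then $I_v=\Delta$.
* **(L2)** If $m\ge3$ and $I_v$ contains exactly one movable vertex $\alpha$, then $I_v=\{\alpha_2,\alpha_4,\dots,\alpha_{2m-2},\alpha\}$. For real $v$, this is the index of $\mathfrak{so}^*(4m)$.
* **(L3)** If $m=2$, then $\alpha_2\notin I_v$ exactly when $v$ is real and the form is $\mathfrak{so}(8)$ or $\mathfrak{so}(7,1)$.

### 5.2. Only the listed pairs occur

Take two profinitely commensurable irreducible lattices in $G$, coming from $\mathbf G/k$ and $\mathbf G'/k'$. There is a bijection between the places of $k$ and $k'$ under which the local fields and the local groups are isomorphic. This is deduced from adelic superrigidity [KK1] in the proof of [Ka, Theorem 1], without any restriction on the type.

Suppose $\operatorname{rank}_k\mathbf G>\operatorname{rank}_{k'}\mathbf G'$. By (H), the same non-movable vertices are distinguished for both groups.

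Neither group has two distinguished movable vertices. Otherwise, both would be quasi-split by (L1) and (H). Every subgroup of $\operatorname{Aut}\Delta$ has the same orbits as one of its cyclic subgroups. So by Chebotarev's theorem, the rank of a quasi-split group is the minimum of its local ranks, and the two ranks would agree.

Thus $\mathbf G$ has exactly one distinguished movable vertex $\alpha$, the group $\mathbf G'$ has none, and the ranks differ by one. The vertex $\alpha$ is Galois invariant and lies in every $I_v(\mathbf G)$.

If $m\ge3$, the Galois action on $\Delta$ is therefore trivial. At each place, $\mathbf G$ is either split or as in (L2), and the latter happens at least once. So $\operatorname{rank}_k\mathbf G=m$ and $G$ is as in (c).

If $m=2$, no $I_v(\mathbf G)$ is empty, so $\mathfrak{so}(8)$ does not occur. By (L3) and (H), $\operatorname{rank}_k\mathbf G$ is 1 if $G$ has a factor $\mathfrak{so}(7,1)$, and 2 otherwise.

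### 5.3. The listed pairs occur

The next lemma is a uniform version of the constructions in [Ka, §2].

**Lemma 3.** *Let $\tau$ be an involution of $\Delta$. Let $w_1,w_2$ be distinct finite places at which $\mathbf G$ is of inner type and $\tau I_{w_i}(\mathbf G)\ne I_{w_i}(\mathbf G)$. Then $\mathbf G$ has an inner form $\mathbf G'$, isomorphic to $\mathbf G$ over every completion, with $I_{w_i}(\mathbf G')=\tau I_{w_i}(\mathbf G)$ and with all other $I_v$ unchanged.*

*Proof.* Let $\mathbf G_0$ be the adjoint quasi-split inner form, and let $\eta\in H^1(k,\mathbf G_0)$ define $\mathbf G$. Let $Z\cong(\mathbb Z/2)^2$ be the coweight lattice modulo the coroot lattice. By [Ko, Theorem 1.2 and Proposition 2.6], there are functorial maps to the coinvariants
$$\kappa_v:H^1(k_v,\mathbf G_0)\to Z_{\operatorname{Gal}(k_v)},$$
which are bijective for finite $v$. A family of local classes, almost all trivial, comes from a global class if and only if its images sum to zero in $Z_{\operatorname{Gal}(k)}$.

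The group $\mathbf G_0$ splits over $k_{w_i}$, so $\tau$ lifts to a $k_{w_i}$-automorphism. Replace $\eta_{w_i}$ by $\tau\eta_{w_i}$ for $i=1,2$. This preserves the isomorphism class of the local group and applies $\tau$ to its index. Since the index changes, the value of $\kappa_{w_i}$ changes by a nonzero element of $(\tau-1)Z$. That group has order 2, so the two changes cancel. Hence the new family comes from a global class. ∎

Let $G$ be as in (a), (b) or (c). Choose a number field $k$ with one real place for each absolutely simple factor of $G$ and one complex place for each complex factor. Choose three finite places $w_1,w_2,w_3$.

*Cases (a) and (b).* Write the factor at a real place $v$ as $\mathfrak{so}(r_v,s_v)$ with $r_v,s_v\ge1$, using $\mathfrak{so}^*(8)\cong\mathfrak{so}(6,2)$. By weak approximation there is a 6-dimensional diagonal quadratic form $q_0$ over $k$ such that

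* $q_0$ has signature $(r_v-1,s_v-1)$ at each real place $v$;
* at each $w_i$, it is the sum of a hyperbolic plane and the anisotropic 4-dimensional form.

Put $\mathbf G=\operatorname{Spin}(q_0\perp\langle1,-1\rangle)$.

*Case (c).* Choose a quaternion algebra $D$ that ramifies at $w_1,w_2,w_3$, and at exactly those real places that belong to factors $\mathfrak{so}^*(4m)$. Let it ramify at one more finite place if parity requires. Let $\mathbf G$ be the spin group of the hyperbolic skew-hermitian form of dimension $2m$ over $D$.

In all cases $\prod_{v\mid\infty}\mathbf G(k_v)$ is locally isomorphic to $G$, and $\mathbf G$ has a distinguished movable vertex $\alpha$. At each $w_i$, the group is of inner type and $\alpha$ is the only movable vertex in $I_{w_i}(\mathbf G)$.

Apply Lemma 3 at $w_1,w_2$ with an involution $\tau$ that moves $\alpha$. Then $I_{w_1}(\mathbf G')\cap I_{w_3}(\mathbf G')$ contains no movable vertex. By (H),
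$$\operatorname{rank}_k\mathbf G'=\operatorname{rank}_k\mathbf G-1.$$

Both groups have finite congruence kernel. For $m=2$ this is Theorem B, since they are non-trialitarian and $G$ has real rank at least 2. For $m\ge3$ it is [Rag2], since both $k$-ranks are at least 2.

The profinite completions of their arithmetic subgroups are therefore commensurable with compact open subgroups of their groups of finite adelic points. These adelic groups are isomorphic, because $\mathbf G$ and $\mathbf G'$ are isomorphic at every finite place [KK2, Lemma 2.6]. We obtain profinitely commensurable irreducible lattices in $G$ with different ℚ-ranks. By §5.2, these ranks form the stated pair. ∎

The Corollary follows by passing to torsion-free subgroups of finite index.

**Remark.** For $G=\mathrm{SO}^0(7,1)$, the same construction over $\mathbb Q$ gives a uniform and a non-uniform lattice with commensurable *congruence* completions. By Theorem C their profinite completions are not commensurable. So the hyperbolic case of Theorem A cannot be read off from congruence completions.
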